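\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\Cp}{\mathcal C_p}
\newcommand{\R}{\mathbb R}
\newcommand{\mean}{\mathsf m}
\newcommand{\vt}{\mathbin{\overline\otimes}}

\title[Embeddings of noncommutative $L_p$-spaces]
{Type III $L_p$-spaces, $0<p\ne2<\infty$, do not embed into
semifinite $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L51; Secondary 46B03, 46L10}
\keywords{Noncommutative $L_p$-space, isomorphic embedding, type III algebra,
flow of weights}

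\begin{document}
\begin{abstract}
Let $0<p\ne2<\infty$. We prove that $L_p(M)$ is not isomorphic to a subspace
of $L_p(N)$ if $M$ is of type III and $N$ is semifinite. This was known only
for $p<2$. More generally, for arbitrary von Neumann algebras, an isomorphic
embedding of $L_p(M)$ into $L_p(N)$ yields a normal unital positive equivariant
map from the flow of weights of $N$ to that of $M$. The converse holds, with an
isometric embedding, when $M$ is hyperfinite of type III with separable predual.
We also extend the Haagerup--Rosenthal--Sukochev embedding diagram to all
$0<p\ne2<\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Non-embedding theorems are the main tool for telling noncommutative
$L_p$-spaces apart. We write $X\hookrightarrow Y$ if the complex quasi-Banach
space $X$ is linearly isomorphic to a subspace of $Y$. For $1\le p\ne2<\infty$,
neither the Schatten class $\Cp$ nor $L_p:=L_p(0,1)$ embeds into the other
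\cite{McC,AL}. Moreover, $\Cp$ does not embed into the $L_p$-space of any finite
von Neumann algebra. This is due to Sukochev \cite{Su} for $p>2$, to Haagerup,
Rosenthal and Sukochev \cite{HRS} for $1\le p<2$, and to Sukochev and Xu
\cite{SX} for $p<1$.

Whether type III algebras can be separated from semifinite ones in the same way
was asked in \cite[p.~5]{HRS}, \cite[Problem~10.9]{PX} and
\cite[Problem~2]{ORS}. Huang and Sukochev \cite[Theorem~1.1]{HSu} recently proved
that $L_p(M)\not\hookrightarrow L_p(N)$ for $M$ of type III, $N$ semifinite and
$0<p<2$. For $p>2$ they excluded complemented embeddings, by duality. Our first
result covers the whole range. Throughout, von Neumann algebras are nonzero and
$L_p(M)$ is the Haagerup space.

\begin{theorem}\label{thm:type}
Let $M$ be a type III von Neumann algebra and $N$ a semifinite one. Then
$L_p(M)\not\hookrightarrow L_p(N)$ for every $0<p\ne2<\infty$.
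\end{theorem}

By duality, $L_p(M)$ is not isomorphic to a quotient of $L_p(N)$ either, for
$1<p\ne2<\infty$.

A finer invariant than the type is the flow of weights $\F(M)$. Following
\cite{GHZ}, we write $\F(N)\to\F(M)$ if there is a normal unital positive
equivariant map from $\F(N)$ to $\F(M)$. Haagerup and Musat \cite{HM} used such
maps to distinguish preduals up to complete isomorphism. Gao, Huang and Zhu
\cite[Theorem~1.1]{GHZ} proved that $L_p(M)\hookrightarrow L_p(N)$ is equivalent
to $\F(N)\to\F(M)$ when $1\le p<2$ and both algebras are hyperfinite of type III
with separable preduals. For these algebras they also characterized isomorphism
of the $L_p$-spaces for $1\le p\ne2<\infty$. We obtain the map of flows with no
hypothesis on the algebras and for every $p\ne2$. Theorem~\ref{thm:type} is a
consequence.

\begin{theorem}\label{thm:flow}
Let $M$ and $N$ be arbitrary von Neumann algebras. If
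$L_p(M)\hookrightarrow L_p(N)$ for some $0<p\ne2<\infty$, then $\F(N)\to\F(M)$.
\end{theorem}

When $M$ is hyperfinite of type III, there is no other obstruction. We write
$M\preccurlyeq N$ if $M$ is isomorphic to the range of a faithful normal
conditional expectation on a corner $fNf$.

\begin{theorem}\label{thm:criterion}
Let $M$ be a hyperfinite type III von Neumann algebra with separable predual,
and let $N$ be any von Neumann algebra. The following are equivalent.
\begin{enumerate}
\item $L_p(M)\hookrightarrow L_p(N)$ for some $0<p\ne2<\infty$.
\item $\F(N)\to\F(M)$.
\item $M\preccurlyeq N$.
\item For every $0<p<\infty$, the space $L_p(M)$ is isometric to a subspace of
$L_p(N)$, which is $1$-complemented if $p\ge1$.
\end{enumerate}
\end{theorem}

For example, the hyperfinite $\mathrm{III}_1$ factor $R_\infty$ has trivial
flow. Hence, for $p\ne2$, we have $L_p(R_\infty)\hookrightarrow L_p(N)$ if and
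only if $\F(N)$ has an invariant normal state.

The same method applies to semifinite algebras. Let $R$ be the hyperfinite
$\mathrm{II}_1$ factor, let $S_p=(\bigoplus_n\Cp^n)_{\ell_p}$, and write
$L_p(X)=L_p((0,1);X)$ for a quasi-Banach space $X$.

\begin{theorem}\label{thm:diagram}
For every $0<p\ne2<\infty$, we have
\begin{gather*}
 S_p\not\hookrightarrow L_p,\qquad L_p\not\hookrightarrow\Cp,\qquad
 \Cp\not\hookrightarrow L_p(R),\qquad
 L_p(S_p)\not\hookrightarrow\Cp\oplus L_p,\\
 L_p(\Cp)\not\hookrightarrow\Cp\oplus L_p(R),\qquad
 L_p(R)\not\hookrightarrow L_p(\Cp),\qquad
 L_p(R\vt B(\ell_2))\not\hookrightarrow L_p(R)\oplus L_p(\Cp).
\end{gather*}
\end{theorem}

For $1\le p<2$ this is contained in \cite{HRS}, and the first line largely
follows from the classical results above. We know of no earlier proof of the
second line for other values of $p$. These relations imply all the
non-embeddings in the Hasse diagram of the thirteen hyperfinite semifinite
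spaces \cite[Figure~1]{HRS}. Indeed, if no path of that diagram leads from $X$
to $Y$, then one of the seven left-hand sides is a summand of $X$, while $Y$
embeds into the corresponding right-hand side. The edges come from inclusions of
algebras. Thus the diagram, and its extension by $L_p(R_\infty)$ in
\cite[Figure~1]{HSu}, are valid for all $0<p\ne2<\infty$.

The proofs in \cite{HSu,GHZ} average a given embedding $T$ over unitary groups
of finite-dimensional subalgebras. They rely on the fact that, for $p<2$, the set
of all $T(ux)$ with $u$ unitary is $p$-equiintegrable. We keep the truncated
second moment of \cite{HSu} and the two successive averages of \cite{GHZ}.
However, we average only the spectral data of $Tx$, regarded as a positive
functional on $\F(N)$, and we discard the singular part of each average. The main
new point is Lemma~\ref{lem:overlap}, which shows that a fixed proportion of the
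mass survives, also when $p>2$.

Section~\ref{sec:key} proves Theorem~\ref{thm:flow} for hyperfinite type III
algebras $M$ with separable predual. Section~\ref{sec:general} removes this
assumption and proves Theorems~\ref{thm:type} and~\ref{thm:criterion}.
Section~\ref{sec:semifinite} proves Theorem~\ref{thm:diagram} and does not depend
on Section~\ref{sec:general}.

\section{Preliminaries}
\subsection{Notation and standard results}\label{sec:notation}

Our general references are \cite{Ta,PX,HJX}. Let $\U(M)$ be the unitary group of
$M$. Let $\widetilde M=M\rtimes_\sigma\R$ be the core of $M$, with dual action
$\theta$ and canonical trace $\tau$, so that $\tau\circ\theta_s=e^{-s}\tau$. The
space $L_p(M)$ consists of the $\tau$-measurable operators $x$ with
$\theta_s(x)=e^{-s/p}x$, and $\|x\|_p^p=\tau(1_{(1,\infty)}(|x|))$. We identify
$M_*$ with $L_1(M)$.

The map $\varphi\mapsto\varphi^{1/p}$ is continuous from $M_*^+$ to $L_p(M)$
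\cite[Lemma~3.2]{Ra}. For $x\in L_p(M)$, the map $u\mapsto ux$ is continuous from
$\U(M)$, with the strong topology, to $L_p(M)$ \cite[Lemma~2.3]{Ju}. If $M$ is
$\sigma$-finite and $M\preccurlyeq N$, then assertion (4) of
Theorem~\ref{thm:criterion} holds; see \cite{HJX} and \cite[Section~5.1]{HSu}.

A \emph{flow} is an abelian von Neumann algebra $\F$ with a continuous action
$\theta$ of $\R$. A \emph{map of flows} is a normal unital positive equivariant
linear map. The flow of weights is $\F(M)=Z(\widetilde M)$. Its fixed-point
algebra is $Z(M)$. If a projection $f\in M$ has central support $z$, then
$\F(fMf)\cong\F(zM)=z\F(M)$.

The predual of a flow is an $L_1$-space. In particular, its norm is additive on
the positive cone, and norm-bounded monotone nets converge. For $\lambda>0$, put
\[
 \Delta_\lambda\mu=\lambda\,\mu\circ\theta_{\log\lambda}\qquad(\mu\in\F_*).
\]
Then $\Delta_\lambda$ is a lattice isomorphism which multiplies norms by
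$\lambda$, and $\Delta_\lambda\Delta_{\lambda'}=\Delta_{\lambda\lambda'}$.

\begin{lemma}\label{lem:semifinite}
\textup{(i)} If $M$ is semifinite, then $\F(N)\to\F(M)$ for every $N$.

\textup{(ii)} Let $M$ be of type III and let $\Lambda:\F(N)\to\F(M)$ be a map of
flows. If $z\in Z(N)$ is a projection and $zN$ is semifinite, then
$\Lambda(z)=0$.
\end{lemma}

\begin{proof}
The flow of a semifinite algebra $A$ is $Z(A)\vt L_\infty(\R)$, with
$(\theta_sf)(t)=f(t+s)$. For (i), take a normal state $\mu$ on $\F(N)$ and send
$a$ to the function $t\mapsto\mu(\theta_ta)1$.

For (ii), choose $a\in\F(N)_+$ with $\int\theta_s(a)\,ds=z$. Then $b=\Lambda(a)$
satisfies $\int\theta_s(b)\,ds=\Lambda(z)\in Z(M)$. Suppose that
$\Lambda(z)\ne0$. Multiplying $b$ by an element of $Z(M)_+$, we may assume that
this integral is a nonzero central projection $q$. Then
$y\mapsto\int\theta_s(by)\,ds$ is a normal conditional expectation from the
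semifinite algebra $q\widetilde M$ onto $qM$. The range of such an expectation is
semifinite \cite{To}, which is a contradiction.
\end{proof}

\subsection{The Haagerup--St{\o}rmer theorem}

For $y\in L_p(M)$, define $\widehat y\in\F(M)_*^+$ by
$\widehat y(z)=\tau(z\,1_{(1,\infty)}(|y|))$. The scaling properties of $\tau$
and $y$ give
\begin{equation}\label{eq:hat}
 \|\widehat y\|=\|y\|_p^p,\qquad
 \widehat{\lambda y}=\Delta_{\lambda^p}\widehat y\quad(\lambda>0).
\end{equation}
Taking $p=1$ defines $\widehat\varphi$ for $\varphi\in M_*^+$. The map
$\varphi\mapsto\widehat\varphi$ is additive on functionals with orthogonal
supports. Its value does not change when $\varphi$ is conjugated by a partial
isometry whose initial projection dominates the support of $\varphi$.

\begin{theorem}[{\cite[Main Theorem]{HSt}}]\label{thm:hst}
Let $M$ be of type III with separable predual. Then
\[
 \inf_{u\in\U(M)}\|u\varphi u^*-\psi\|=\|\widehat\varphi-\widehat\psi\|
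 \qquad(\varphi,\psi\in M_*^+).
\]
A functional $\omega\in\F(M)_*^+$ is of the form $\widehat\varphi$ if and only if
$\omega\circ\theta_s\ge e^{-s}\omega$ for all $s\ge0$.
\end{theorem}

For such $M$ and each $\mu\in\F(M)_*^+$, we may therefore fix
$\varphi_\mu\in M_*^+$ with
\begin{equation}\label{eq:phimu}
 \widehat{\varphi_\mu}=\int_0^\infty e^{-s}\,\mu\circ\theta_{-s}\,ds .
\end{equation}
The right-hand side is additive in $\mu$ and commutes with every
$\Delta_\lambda$. Also, $\|\varphi_\mu\|=\|\mu\|$.

\section{The key result for the proof of Theorem~\ref{thm:flow}:
the hyperfinite case}\label{sec:key}

From now on, $0<p\ne2<\infty$ is fixed.

\begin{theorem}\label{thm:key}
Let $M$ be hyperfinite of type III with separable predual, and let $N$ be
arbitrary. If $L_p(M)\hookrightarrow L_p(N)$, then $\F(N)\to\F(M)$.
\end{theorem}

\subsection{Gauges}

Let $M$ and $N$ be arbitrary, and write $\F(N)_*=L_1(Y)$ for a measure space $Y$.
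The operators $\Delta_\lambda$ extend by monotone limits to positive measurable
functions. We fix a bounded measurable function $\chi\ge0$ with
$\Delta_\lambda\chi=\chi$ for all $\lambda$. Only Section~\ref{sec:semifinite}
needs $\chi\ne0$. Until then the reader may take $\chi=0$, in which case (G4)
below follows from (G1).

A map $H:L_p(M)\to L_1(Y)_+$ is a \emph{gauge} if the following conditions hold
for some $0<c\le C<\infty$.
\begin{enumerate}
\item[(G1)] $H(\lambda x)=\Delta_{\lambda^p}H(x)$ for $\lambda>0$, and
$c\|x\|_p^p\le\|H(x)\|\le C\|x\|_p^p$.
\item[(G2)] $H(\sum_j\lambda_jx_j)\le\sum_jH(x_j)$ for finite sums with
$\lambda_j\in\mathbb C$ and $\sum_j|\lambda_j|\le1$.
\item[(G3)] $H(x+y)+H(x-y)\le2H(x)+2H(y)$ if $p<2$. The reverse inequality holds
if $p>2$.
\item[(G4)] If $p<2$, then $\sup_{\|x\|_p=1}\|H(x)\wedge\delta\chi\|\to0$ as
$\delta\downarrow0$. If $p>2$, then $\|(H(x)-c\chi)_+\|\ge c$ whenever
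$\|x\|_p=1$.
\end{enumerate}
By (G1) and the invariance of $\chi$, both norms in (G4) are homogeneous of
degree $p$ in $x$.

Every gauge is norm continuous. Indeed, for $0<\lambda<1$, condition (G2) gives
$H(x)\le H(x/\lambda)$ and $H(y)\le H(x/\lambda)+H((y-x)/(1-\lambda))$. Hence
\[
 \|(H(y)-H(x))_+\|\le C(\lambda^{-p}-1)\|x\|_p^p+C(1-\lambda)^{-p}\|y-x\|_p^p,
\]
and we may interchange $x$ and $y$.

To construct a gauge, put
\[
 I=(0,1),\ \ g(t)=\min\{t,1\}\quad\text{if }p<2,\qquad
 I=(1,\infty),\ \ g(t)=(t-1)_+\quad\text{if }p>2.
\]
For $y\in L_p(N)$, define
\begin{equation}\label{eq:G}
 G(y)(z)=\tau\bigl(z\,g(|y|^2)\bigr)=\int_I\widehat{r^{-1/2}y}\,(z)\,dr
 \qquad(z\in\F(N)_+).
\end{equation}

\begin{lemma}\label{lem:gauge}
If $T:L_p(M)\to L_p(N)$ is an isomorphic embedding, then $G\circ T$ satisfies
\textup{(G1)--(G3)}.
\end{lemma}

\begin{proof}
It suffices to check the conditions for $G$. By \eqref{eq:hat}, we have
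\[
 \|G(y)\|=\|y\|_p^p\int_Ir^{-p/2}\,dr=\frac{2}{|p-2|}\|y\|_p^p
\]
and $G(\lambda y)=\Delta_{\lambda^p}G(y)$. This is (G1).

The other two conditions can be tested on projections $z\in\F(N)$, so we work in
$z\widetilde M$. The distribution function $d_t(y)=\tau(1_{(t,\infty)}(|y|))$
satisfies $d_{s+t}(y_1+y_2)\le d_s(y_1)+d_t(y_2)$; see \cite{FK}. Thus
$d_t(\sum_j\lambda_jy_j)\le\sum_jd_t(y_j)$ if $\sum_j|\lambda_j|\le1$. Taking
$t=r^{1/2}$ and integrating over $r\in I$ proves (G2).

As $e$ runs over the projections of finite trace, we have
\[
 \tau(g(|y|^2))=
 \begin{cases}
  \min_e\bigl(\tau(e)+\|y(1-e)\|_{L_2(\tau)}^2\bigr),&p<2,\\
  \max_e\bigl(\|ye\|_{L_2(\tau)}^2-\tau(e)\bigr),&p>2.
 \end{cases}
\]
Indeed, the required inequalities follow by compressing $g(|y|^2)\le1$ and
$g(|y|^2)\le|y|^2$ in the first case, and $|y|^2\le1+g(|y|^2)$ in the second.
Equality holds for $e(y)=1_{(1,\infty)}(|y|)$. Given $y_1,y_2$, put $e_j=e(y_j)$
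and $e=e_1\vee e_2$. Then
\[
 \tau(e)\le\tau(e_1)+\tau(e_2),\qquad
 \|y_j(1-e)\|_{L_2(\tau)}\le\|y_j(1-e_j)\|_{L_2(\tau)},\qquad
 \|y_je\|_{L_2(\tau)}\ge\|y_je_j\|_{L_2(\tau)}.
\]
Use this $e$ in the formulas for $y_1+y_2$ and $y_1-y_2$. The parallelogram
identity in $L_2(\tau)$ gives (G3).
\end{proof}

\subsection{Overlaps along a unitary orbit}

\begin{lemma}\label{lem:overlap}
Let $H$ be a gauge. There are $\eta>0$ and $k\ge1$ with the following property.
For every $x\in L_p(M)$ with $\|x\|_p=1$, there are $u_1,\dots,u_k\in\U(M)$ such
that $\rho=\max_jH(u_jx)$ satisfies, for all $u\in\U(M)$,
\begin{align}
 \|(H(ux)-\rho)_+\|&\le\eta\qquad\text{if }p<2,\label{eq:small}\\
 \|((H(ux)\wedge\rho)-\eta\chi)_+\|&\ge\eta\qquad\text{if }p>2.\label{eq:large}
\end{align}
If $p<2$, then $\eta>0$ may be prescribed arbitrarily.
\end{lemma}

\begin{proof}
Suppose that the property fails for $\eta$, $k$ and a unit vector $x$. For
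unitaries $u_1,\dots,u_k$ and $\varepsilon\in\{-1,1\}^k$, write $x_j=u_jx$ and
$x_\varepsilon=\sum_j\varepsilon_jx_j$. Let $\mathbb E$ be the average over
$\varepsilon$.

\emph{The case $p<2$.} We can choose the $u_j$ successively so that each new
unitary increases $\|\max_jH(x_j)\|$ by more than $\eta$. Thus
$\|\max_{j\le k}H(x_j)\|>k\eta$. By polar decomposition, $x=ab$ with unit vectors
$a\in L_2(M)$ and $b\in L_{2p/(2-p)}(M)$. H\"older's inequality gives
\[
 \mathbb E\|x_\varepsilon\|_p^p
 \le\Bigl(\mathbb E\Bigl\|\sum_j\varepsilon_ju_ja\Bigr\|_2^2\Bigr)^{p/2}=k^{p/2}.
\]
If $\varepsilon'$ differs from $\varepsilon$ exactly in the $j$th place, then
$x_j=\pm\frac12(x_\varepsilon-x_{\varepsilon'})$. By (G2), it follows that
$H(x_j)\le2\,\mathbb EH(x_\varepsilon)$ for every $j$. Hence $k\eta<2Ck^{p/2}$.
For any given $\eta$, this is false when $k$ is large.

\emph{The case $p>2$.} We can choose the $u_j$ successively so that
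\begin{equation}\label{eq:disjoint}
 \|((H(x_i)\wedge H(x_j))-\eta\chi)_+\|<\eta\qquad(i<j\le k).
\end{equation}
Since $\mathbb E\,x_\varepsilon^*x_\varepsilon=kx^*x$ and $L_{p/2}(M)$ is a
normed space, there is $\varepsilon$ with $\|x_\varepsilon\|_p^2\ge k$. Put
$b_i=H(2kx_i)$. For every $j$, we have
\[
 x_\varepsilon=\frac{\varepsilon_j}2(2x_j)
   +\sum_{i\ne j}\frac{\varepsilon_i}{2k}(2kx_i),
 \qquad\text{so}\qquad
 H(x_\varepsilon)\overset{\text{(G2)}}{\le}H(2x_j)+\sum_{i\ne j}b_i .
\]
At each point of $Y$, use an index $j$ for which $b_j$ is largest. We obtain
\[
 H(x_\varepsilon)\le\sum_jH(2x_j)+\sum_{i<j}b_i\wedge b_j .
\]
If $k^2\eta\le c$, this implies
\[
 (H(x_\varepsilon)-c\chi)_+\le\sum_jH(2x_j)
   +\sum_{i<j}((b_i\wedge b_j)-\eta\chi)_+ .
\]
The terms of the last sum are the images under $\Delta_{(2k)^p}$ of the functions
in \eqref{eq:disjoint}. Taking norms and using (G4), we get
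\[
 ck^{p/2}\le2^pCk+k^2(2k)^p\eta .
\]
Since $p>2$, this is false if we first take $k$ large and then $\eta$ small.
\end{proof}

\subsection{The normal part of a unitary average}

\begin{proposition}\label{prop:average}
Let $M$ be hyperfinite with separable predual, and let $H_0$ be a gauge. There is
a gauge $H$ such that $H(uxv)=H(x)$ for all $u,v\in\U(M)$ and $x\in L_p(M)$, and
\begin{equation}\label{eq:dominated}
 H(x)(z)\le\sup_{u,v\in\U(M)}H_0(uxv)(z)\qquad(z\in\F(N)_+).
\end{equation}
If $x$ and $y$ have orthogonal left supports, then
\begin{equation}\label{eq:additive}
 H(x+y)\le H(x)+H(y)\quad(p<2),\qquad H(x+y)\ge H(x)+H(y)\quad(p>2).
\end{equation}
\end{proposition}

\begin{proof}
Let $(M_n)$ be an increasing sequence of unital finite-dimensional subalgebras
generating $M$, and let $\mathcal V$ be a free ultrafilter on $\mathbb N$. Let
$\pi:\F(N)^*\to\F(N)_*$ assign to a functional its normal part
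\cite[Section~III.2]{Ta}. The projection $\pi$ is linear and positive, it
commutes with automorphisms of $\F(N)$, and $\pi\omega\le\omega$ for
$\omega\ge0$. For a bounded norm continuous function $f:\U(M)\to L_1(Y)$, put
\[
 \mean_uf(u)=\pi\Bigl(\text{weak$^*$-}\lim_{n\to\mathcal V}
     \int_{\U(M_n)}f(u)\,du\Bigr),
\]
where $du$ is normalized Haar measure. This mean is linear and positive. It fixes
constants, commutes with every $\Delta_\lambda$, and is invariant under right
translation by $\bigcup_n\U(M_n)$. For $f\ge0$ and $z\ge0$, we have
$(\mean_uf(u))(z)\le\sup_uf(u)(z)$. Finally,
\begin{equation}\label{eq:mass}
 0\le f(u)\le\rho\in L_1(Y)\ \text{ for all }u
 \quad\Longrightarrow\quad\|\mean_uf(u)\|\ge\inf_u\|f(u)\|,
\end{equation}
because in this case the weak$^*$ limit is dominated by $\rho$, and is therefore
normal.

Put $H_1(x)=\mean_uH_0(ux)$. Then $H_1$ satisfies (G2), (G3), and the identity
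and the upper bound in (G1). To prove the remaining conditions, let $\|x\|_p=1$,
and take $\eta,k,\rho$ from Lemma~\ref{lem:overlap} for $H_0$.

Let $p<2$. With $\eta=c/2$, it follows from \eqref{eq:small} and \eqref{eq:mass}
that
\[
 \|H_1(x)\|\ge\|\mean_u(H_0(ux)\wedge\rho)\|\ge c/2 .
\]
For arbitrary $\eta$, we have $H_1(x)\le\rho+\mean_u(H_0(ux)-\rho)_+$, so
\[
 \|H_1(x)\wedge\delta\chi\|\le k\sup_{\|y\|_p=1}\|H_0(y)\wedge\delta\chi\|+\eta .
\]
Since $k$ does not depend on $x$, this proves (G4).

Let $p>2$, and put $\xi=\mean_u((H_0(ux)\wedge\rho)-\eta\chi)_+$. Then
$\xi\le H_1(x)$, and $\|\xi\|\ge\eta$ by \eqref{eq:large} and \eqref{eq:mass}.
Since $\xi\le(\rho-\eta\chi)_+$, we have $\chi\le\rho/\eta$ on the support of
$\xi$. As $\|\rho\|\le kC$, we obtain
\[
 \|H_1(x)\|\ge\|(H_1(x)-c'\chi)_+\|\ge\eta-c'kC/\eta\ge c'
\]
for a sufficiently small $c'>0$ independent of $x$.

Thus $H_1$ is a gauge in both cases. We have $H_1(ux)=H_1(x)$ for
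$u\in\bigcup_n\U(M_n)$. This group is strongly dense in $\U(M)$ by Kaplansky's
theorem, so the identity holds for all $u\in\U(M)$ by continuity. The map
$x\mapsto H_1(x^*)$ is also a gauge. Applying the same argument to it, we see
that $H(x)=\mean_vH_1(xv^*)$ is a gauge which is invariant on the right. It
inherits left invariance from $H_1$, and it satisfies \eqref{eq:dominated}.

If $x$ and $y$ have orthogonal left supports, then $x-y=u(x+y)$ for a unitary
$u$. Hence \eqref{eq:additive} follows from (G3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Take $\chi=0$. Lemma~\ref{lem:gauge} and Proposition~\ref{prop:average} give a
gauge $H$ which is invariant on both sides. The map
$\varphi\mapsto H(\varphi^{1/p})$ is continuous on $M_*^+$ and constant on
unitary orbits. By Theorem~\ref{thm:hst}, its value depends only on
$\widehat\varphi$. With $\varphi_\mu$ as in \eqref{eq:phimu}, define
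\[
 h:\F(M)_*^+\to\F(N)_*^+,\qquad h(\mu)=H(\varphi_\mu^{1/p}).
\]
By \eqref{eq:hat} and (G1), we have
\[
 h(\Delta_\lambda\mu)=H((\lambda\varphi_\mu)^{1/p})=\Delta_\lambda h(\mu),
 \qquad c\|\mu\|\le\|h(\mu)\|\le C\|\mu\| .
\]
Choose isometries $J_1,J_2\in M$ with orthogonal ranges. The functional
$\psi=J_1\varphi_\mu J_1^*+J_2\varphi_\nu J_2^*$ satisfies
$\widehat\psi=\widehat{\varphi_{\mu+\nu}}$. By \eqref{eq:additive}, the map $h$
is therefore subadditive if $p<2$ and superadditive if $p>2$.

We now use the Riesz--Kantorovich construction. The finite decompositions
$\mu=\sum_j\mu_j$ with $\mu_j\ge0$ are directed by refinement, by the Riesz
decomposition property. The sums $\sum_jh(\mu_j)$ form a monotone net, with norms
between $c\|\mu\|$ and $C\|\mu\|$. Let $K(\mu)$ be its norm limit. Then
$c\|\mu\|\le\|K(\mu)\|\le C\|\mu\|$ and $K\Delta_\lambda=\Delta_\lambda K$. The
decompositions of $\mu+\nu$ which refine the pair $(\mu,\nu)$ are cofinal, so $K$
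is additive. Being additive and positive, $K$ is monotone and positively
homogeneous. It thus extends to a bounded positive linear map
$\F(M)_*\to\F(N)_*$.

By linearity, $K\Delta_\lambda=\Delta_\lambda K$ now gives
$K(\mu\circ\theta_s)=K(\mu)\circ\theta_s$. Hence $K^*:\F(N)\to\F(M)$ is normal,
positive and equivariant. The element $K^*(1)$ is invariant, and $K^*(1)\ge c1$.
The required map is $z\mapsto K^*(1)^{-1}K^*(z)$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:type}--\ref{thm:criterion}}
\label{sec:general}

\subsection{Expected hyperfinite subalgebras}

By a \emph{weighted diagram} we mean a Bratteli diagram with finite vertex sets
$V_0=\{o\},V_1,V_2,\dots$ and finitely many edges from $V_n$ to $V_{n+1}$, in
which each edge $a$ has a weight $w_a>0$. We require that every vertex can be
reached from $o$, and that the weights of the edges leaving any vertex have sum
$1$. For an edge or a path $\gamma$, let $r(\gamma)$ be its endpoint and
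$w_\gamma$ the product of its weights.

Let $A_n$ be the algebra with matrix units $E_{\gamma\gamma'}$, where
$\gamma,\gamma'$ are paths of length $n$ from $o$ with the same endpoint. Embed
$A_n$ into $A_{n+1}$ by $E_{\gamma\gamma'}=\sum_aE_{\gamma a,\gamma'a}$. The
state $\varphi(E_{\gamma\gamma'})=\delta_{\gamma\gamma'}w_\gamma$ satisfies the
KMS condition for
\[
 \sigma_t(E_{\gamma\gamma'})=(w_\gamma/w_{\gamma'})^{it}E_{\gamma\gamma'} .
\]
It therefore extends to a faithful normal state, with modular group $\sigma$, on
the weak closure $P$ of $\bigcup_nA_n$ in the GNS representation. We call $P$ the
\emph{algebra of the diagram}. It is hyperfinite and has separable predual.

A \emph{system} for the diagram in a flow $\F$ is a family of normal states
$\mu_v$ on $\F$, indexed by the vertices, such that
\begin{equation}\label{eq:system}
 \mu_v=\sum_{a\text{ leaves }v}\Delta_{w_a}\mu_{r(a)} .
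\end{equation}
The use of Theorem~\ref{thm:hst} in the next lemma follows Haagerup and Musat
\cite[Theorem~3.5]{HM}; see also \cite[Section~3]{GHZ}.

\begin{lemma}\label{lem:realize}
Let $P$ be the algebra of a weighted diagram. Then $\F(P)$ carries a system. If
$N$ is of type III with separable predual and $\F(N)$ carries a system, then
$P\preccurlyeq N$.
\end{lemma}

\begin{proof}
In $L_1(P)$ we have
$\varphi E_{\gamma\gamma'}=(w_\gamma/w_{\gamma'})E_{\gamma\gamma'}\varphi$. Hence
the states $\varphi^\gamma=w_\gamma^{-1}E_{\gamma\gamma}\varphi$ satisfy
$\varphi^\gamma=E_{\gamma\gamma'}\varphi^{\gamma'}E_{\gamma'\gamma}$, and
$\widehat{\varphi^\gamma}$ depends only on $r(\gamma)$. Moreover,
$\varphi^\gamma=\sum_aw_a\varphi^{\gamma a}$, and the summands have orthogonal
supports. Thus $\mu_{r(\gamma)}=\widehat{\varphi^\gamma}$ is a system in $\F(P)$.

Now let $(\mu_v)$ be a system in $\F(N)$, and let $\psi_v=\varphi_{\mu_v}$ be the
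states on $N$ given by \eqref{eq:phimu}. For $v\in V_n$, choose isometries
$J_a\in N$, indexed by the edges leaving $v$, with $\sum_aJ_aJ_a^*=1$. By
\eqref{eq:system}, the state $\psi'_v=\sum_aw_aJ_a\psi_{r(a)}J_a^*$ satisfies
$\widehat{\psi'_v}=\widehat{\psi_v}$. By Theorem~\ref{thm:hst}, we may multiply
these $J_a$ on the left by one unitary to arrange that
$\|\psi'_v-\psi_v\|\le2^{-n}$. For $\gamma=a_1\cdots a_n$, put
$J_\gamma=J_{a_1}\cdots J_{a_n}$, and define
\[
 \iota(E_{\gamma\gamma'})=J_\gamma J_{\gamma'}^*,\qquad
 \Psi_n=\sum_{|\gamma|=n}w_\gamma J_\gamma\psi_{r(\gamma)}J_\gamma^* .
\]
Then $\iota$ is a unital $*$-homomorphism on $\bigcup_nA_n$, and
$\|\Psi_{n+1}-\Psi_n\|\le2^{-n}$. Let $\Psi=\lim_n\Psi_n$. The identities
\[
 \Psi(\iota(E_{\gamma\gamma'}))=\delta_{\gamma\gamma'}w_\gamma,\qquad
 \Psi\,\iota(E_{\gamma\gamma'})
 =(w_\gamma/w_{\gamma'})\,\iota(E_{\gamma\gamma'})\,\Psi
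\]
hold for $\Psi_n$ when $n\ge|\gamma|$, and hence for $\Psi$. By the second one,
the support $f$ of $\Psi$ commutes with the range of $\iota$, and the modular
group of $\Psi$ on $fNf$ preserves the von Neumann algebra $Q$ generated by
$f\iota(\bigcup_nA_n)$. By the first one, $Q\cong P$. Takesaki's theorem
\cite[Theorem~IX.4.2]{Ta} gives a faithful normal conditional expectation from
$fNf$ onto $Q$.
\end{proof}

The next lemma is a variant of the description of flows by matrix-valued random
walks in \cite{CW,EG}.

\begin{lemma}\label{lem:universal}
Let $\F$ be a $\sigma$-finite flow. There is a weighted diagram with a system in
$\F$ such that $\mathcal G\to\F$ for every flow $\mathcal G$ carrying a system
for this diagram.
\end{lemma}

\begin{proof}
Let $\mu_o=\nu$ be a faithful normal state on $\F$, and enumerate $\mathbb Q$ as
$q_1,q_2,\dots$. Suppose that the diagram and the states $\mu_v$ have been
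constructed up to level $n$, and put $\eta=2^{-n-1}$. Since $\R$ is amenable as a
discrete group, there is a nonempty finite set $S\subset\R$ with
\begin{equation}\label{eq:folner}
 |S\mathbin{\triangle}(S+q)|\le\eta|S|\qquad
 \text{for }q\in\{q_1,\dots,q_n\}\cup\{\log w_\gamma:|\gamma|=n\}.
\end{equation}
For $v\in V_n$ and $s\in S$, approximate the density of $\mu_v\circ\theta_{-s}$
with respect to $\nu$ from below by a simple function. We obtain a finite
partition of unity $(z_k)$ by nonzero projections of $\F$ and numbers
$c_{vsk}\ge0$ such that, with $\nu_k=\nu(z_k\,\cdot\,)/\nu(z_k)$,
\begin{equation}\label{eq:below}
 \sum_kc_{vsk}\nu_k\le\mu_v\circ\theta_{-s},\qquad 1-\eta<\sum_kc_{vsk}<1 .
\end{equation}
Taking $t$ large and rounding down, we may assume that
$c_{vsk}=|S|\,m_{vsk}e^{s-t}$ with integers $m_{vsk}\ge0$.

For each $k$, put a vertex $k$ in $V_{n+1}$, with $\mu_k=\nu_k\circ\theta_t$. For
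each $s\in S$, join $v$ to $k$ by $m_{vsk}$ edges of weight $e^{s-t}$. The
contribution of these edges to \eqref{eq:system} is
$|S|^{-1}\sum_{s,k}c_{vsk}\,\nu_k\circ\theta_s\le\mu_v$. The remainder has some
norm $w\in(0,\eta)$, so it equals $\Delta_w\mu_{v'}$ for a normal state
$\mu_{v'}$. Add a vertex $v'$ and one edge of weight $w$ from $v$ to $v'$.
Finally, delete the vertices $k$ which receive no edge. This completes the
induction.

Let $(\omega_v)$ be a system in $\mathcal G$. If $k$ was deleted, let $\omega_k$
be any normal state on $\mathcal G$. With the data of step $n$, define a unital
positive map
\[
 \Lambda_n:\mathcal G\to\F,\qquad
 \Lambda_n(b)=\frac1{|S|}\sum_{s\in S}\sum_k
   \omega_k(\theta_{s-t}b)\,\theta_{-s}(z_k).
\]
We have $\|\Lambda_n\theta_q-\theta_q\Lambda_n\|\le\eta$ for $q$ as in
\eqref{eq:folner}. By \eqref{eq:below}, $\mu_v(\theta_{-s}z_k)\ge c_{vsk}$. Hence,
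for $v\in V_n$, both states $\mu_v\circ\Lambda_n$ and $\omega_v$ dominate
$|S|^{-1}\sum_{s,k}c_{vsk}\,\omega_k\circ\theta_{s-t}$. It follows that
$\|\mu_v\circ\Lambda_n-\omega_v\|\le2\eta$. Iterating \eqref{eq:system} gives
$\nu=\sum_{|\gamma|=n}w_\gamma\,\mu_{r(\gamma)}\circ\theta_{\log w_\gamma}$, and
similarly for $\omega_o$. Therefore $\|\nu\circ\Lambda_n-\omega_o\|\le3\eta$.

Let $\Lambda$ be a point-weak$^*$ cluster point of $(\Lambda_n)$. It is unital
and positive, and $\nu\circ\Lambda=\omega_o$. Since $\nu$ is faithful, $\Lambda$
is normal. It commutes with $\theta_q$ for rational $q$, and hence for all real
$q$.
\end{proof}

\subsection{Completion of the proofs}

\begin{lemma}\label{lem:separable}
Let $M$ be a $\sigma$-finite type III algebra. There is a type III algebra
$M_0\preccurlyeq M$ with separable predual such that $\F(M_0)\to\F(M)$.
\end{lemma}

\begin{proof}
Form $\widetilde M$ using a faithful normal state $\varphi$. Let $\mathcal S$ be
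the family of countably generated $\sigma^\varphi$-invariant unital von Neumann
subalgebras of $M$. Every countable subset of $M$ lies in a member of
$\mathcal S$. Each $Q\in\mathcal S$ has separable predual and is the range of a
$\varphi$-preserving conditional expectation. This expectation extends to a
$\tau$-preserving one, $E_Q:\widetilde M\to\widetilde Q$.

Let $X_Q$ be the span of the commutators $ab-ba$, where $a\in\widetilde Q$ and
$b\in L_1(\widetilde Q,\tau)$. The annihilator of $X_Q$ in $\widetilde Q$ is
$\F(Q)$. The annihilator of $\bigcup_QX_Q$ in $\widetilde M$ is $\F(M)$, because
the directed family $(\widetilde Q)$ generates $\widetilde M$. Regarding
$b\in L_1(\widetilde Q,\tau)$ as a functional on $\widetilde M$, we obtain
\[
 \|b|_{\F(Q)}\|=\operatorname{dist}(b,X_Q),\qquad
 \|b|_{\F(M)}\|=\inf_{Q'\in\mathcal S}\operatorname{dist}(b,X_{Q'}).
\]
By separability, we can choose $Q_1\subset Q_2\subset\cdots$ in $\mathcal S$ so
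that the infimum is attained at $Q_{n+1}$ for every
$b\in L_1(\widetilde Q_n,\tau)$. Let $M_0\in\mathcal S$ be generated by the
$Q_n$. By density, $\|b|_{\F(M_0)}\|=\|b|_{\F(M)}\|$ for all
$b\in L_1(\widetilde M_0,\tau)$.

By the Hahn--Banach theorem, every unitary $u\in\F(M_0)$ is therefore equal to
$E_{M_0}(z)$ for some contraction $z\in\F(M)$. Then
$E_{M_0}(|z-u|^2)=E_{M_0}(|z|^2)-1\le0$, so $z=u$. Thus $\F(M_0)\subset\F(M)$.
Lemma~\ref{lem:semifinite}(ii), applied to this inclusion, shows that $M_0$ is of
type III.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Decompose $M$ into central summands $z_iM$ such that either $z_iM$ is semifinite,
or $z_iM$ is of type III and $z_i$ is the central support of a $\sigma$-finite
projection $f_i$. Since $\F(M)=\prod_i\F(z_iM)$, it suffices to treat each
summand. Lemma~\ref{lem:semifinite}(i) covers the semifinite ones. For the
others, we replace $M$ by $f_iMf_i$ and apply Lemma~\ref{lem:separable}. We may
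thus assume that $M$ is of type III with separable predual.

Let $P$ be the algebra of the diagram given by Lemma~\ref{lem:universal} for
$\F(M)$. By Lemma~\ref{lem:realize}, we have $P\preccurlyeq M$ and
$\F(P)\to\F(M)$. This map of flows vanishes on the semifinite summand of $P$, by
Lemma~\ref{lem:semifinite}(ii). Hence the type III summand $P_0$ of $P$ is
nonzero, and $\F(P_0)\to\F(M)$. Since
$L_p(P_0)\hookrightarrow L_p(M)\hookrightarrow L_p(N)$, Theorem~\ref{thm:key}
gives $\F(N)\to\F(P_0)$. It remains to compose the two maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
By Theorem~\ref{thm:flow}, an embedding would give a map of flows
$\Lambda:\F(N)\to\F(M)$. Lemma~\ref{lem:semifinite}(ii) would then give
$1=\Lambda(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Theorem~\ref{thm:flow} gives (1)$\Rightarrow$(2). The implication
(3)$\Rightarrow$(4) was recalled in Subsection~\ref{sec:notation}, and
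(4)$\Rightarrow$(1) is trivial.

Assume (2). The support $z$ of the given map of flows is invariant, so
$z\in Z(N)$. Since $\F(M)$ is $\sigma$-finite, so is $zZ(N)$. Hence $z$ is the
central support of a $\sigma$-finite projection $f\in N$, and
$\F(fNf)\to\F(M)$. The algebra $fNf$ is of type III by
Lemma~\ref{lem:semifinite}(ii). Lemma~\ref{lem:separable} now gives a type III
algebra $N_0\preccurlyeq N$ with separable predual and a map of flows
$\Lambda:\F(N_0)\to\F(M)$.

We use the following result \cite[Lemma~3.1]{GHZ}: a hyperfinite type III algebra
$M$ with separable predual has a faithful normal state $\varphi$ and an
increasing sequence of unital finite-dimensional $\sigma^\varphi$-invariant
subalgebras $A_n$ which generate $M$. Put $A_0=\mathbb C$. Let $d_n$ be the
density of $\varphi|_{A_n}$ with respect to the trace which equals $1$ on minimal
projections. Both $d_n^{it}$ and $d_{n+1}^{it}$ implement $\sigma_t^\varphi$ on
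$A_n$. Hence $d_n^{-1}d_{n+1}$ is a positive invertible element of
$A_n'\cap A_{n+1}$. Choose matrix units for the edges of the Bratteli diagram
which diagonalize this element, and use its eigenvalues as weights. Then
$d_n=\sum_\gamma w_\gamma E_{\gamma\gamma}$, so $M$ is the algebra of a weighted
diagram.

By Lemma~\ref{lem:realize}, $\F(M)$ carries a system $(\mu_v)$. Then
$(\mu_v\circ\Lambda)$ is a system in $\F(N_0)$. The same lemma gives
$M\preccurlyeq N_0\preccurlyeq N$, which proves (3).
\end{proof}

\begin{remark}
The implication (2)$\Rightarrow$(3) needs hyperfiniteness. Indeed,
$\F(R_\infty)\to\F(M)$ for every $M$, whereas $M\preccurlyeq R_\infty$ forces $M$
to be injective. We do not know whether (1) implies (4) for nonhyperfinite type
III algebras $M$.
\end{remark}

\section{The proof of Theorem~\ref{thm:diagram}}\label{sec:semifinite}

\begin{proposition}\label{prop:semifinite}
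Let $N$ be semifinite with separable predual, and let
$L_p(M)\hookrightarrow L_p(N)$.
\begin{enumerate}
\item If $M=L_\infty(0,1)$, then $N$ is not atomic.
\item If $M=B(\ell_2)$, then $N$ is not finite.
\item If $M=L_\infty(0,1)\vt B(\ell_2)$, then $N$ is not the direct sum of an
atomic algebra and a finite algebra.
\item If $M=R$, then $N$ is not of type \textup I.
\item If $M=R\vt B(\ell_2)$, then $N$ is not the direct sum of a type \textup I
algebra and a finite algebra.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $N=\int_\Omega^\oplus N_\omega\,dm(\omega)$ as a direct integral of
factors, with trace $\tau_N=\int\tau_\omega\,dm$. We take $m$ to be
$\sigma$-finite with atoms of mass one, and $\tau_\omega$ to be the usual trace
when $N_\omega$ is of type I. Then $\widetilde N=N\vt L_\infty(0,\infty)$, with
trace $\tau_N\otimes pt^{p-1}dt$, and $y\in L_p(N,\tau_N)$ corresponds to
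$y\otimes t^{-1}$. Thus $Y=\Omega\times(0,\infty)$, with measure
$m\otimes pt^{p-1}dt$, and
\[
 \widehat y(\omega,t)=\tau_\omega(1_{(t,\infty)}(|y_\omega|)),\qquad
 (\Delta_{\lambda^p}f)(\omega,t)=f(\omega,t/\lambda).
\]
Let $Y_{\rm I}$, $Y_{\rm at}$ and $Y_{\rm fin}$ be the parts of $Y$ corresponding
to the type I, atomic and finite summands of $N$. Let $\chi$ be the indicator of
$Y_{\rm I}$.

For $L>1$, split the integral in \eqref{eq:G} according to whether
$r\in[1/L,L]$. We obtain
\begin{equation}\label{eq:split}
 \widehat{y/2}\le G(y)\le L\,\widehat{L^{1/2}y}+b,\qquad
 b\ge0,\quad\|b\|\le\kappa(L)\|y\|_p^p,
\end{equation}
where $\kappa(L)=\int_{I\setminus[1/L,L]}r^{-p/2}\,dr\to0$ as $L\to\infty$. The
lower bound holds because $g\ge1_{(4,\infty)}$. All functions $\widehat y$ are
integer valued on $Y_{\rm I}$. Hence
\[
 (G(y)-\chi/2)_+\ge\tfrac12\widehat{y/2},\qquad
 \|G(y)\wedge\delta\chi\|\le(\delta L^{p/2}+\kappa(L))\|y\|_p^p .
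\]
If $T$ is the given embedding, these estimates show that $G\circ T$ satisfies
(G4). Let $H$ be the gauge obtained from $G\circ T$ by
Proposition~\ref{prop:average}.

We have $\widehat y(\omega,t)\le\tau_\omega(1)$ everywhere, and
$\widehat y(\omega,t)=0$ on $Y_{\rm at}$ when $t\ge\|y\|_p$. Combine these facts
with \eqref{eq:dominated} and \eqref{eq:split}, and let $L\to\infty$. This yields
\begin{align}
 \int_EH(x)&=o(\|x\|_p^p)\quad\text{as }\|x\|_p\to0,
   &&\text{if }E=Y_{\rm at}\cap\{t>t_0\},\ t_0>0,\label{eq:atomic}\\
 \int_EH(x)&=o(\|x\|_p^p)\quad\text{as }\|x\|_p\to\infty,
   &&\text{if }E\subset Y_{\rm fin},\ \int_E\tau_\omega(1)<\infty .
   \label{eq:finite}
\end{align}

Write $M=A\vt B$, with its usual trace, where $A$ is $\mathbb C$,
$L_\infty(0,1)$ or $R$, and $B$ is $\mathbb C$ or $B(\ell_2)$. Let $a_{n,i}$,
$1\le i\le2^n$, be the indicators of the dyadic intervals in
$L_\infty(0,1)\subset R$. Let $q_n\in B$ be a projection of rank $2^n$, whenever
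there is one. Put
\[
 \alpha_n=\sum_iH(a_{n,i}\otimes q_0)\quad\text{if }A\ne\mathbb C,\qquad
 \beta_n=2^{-n}H(1\otimes q_n)\quad\text{if }B\ne\mathbb C .
\]
All these functions have norm between $c$ and $C$. By \eqref{eq:additive} and
unitary invariance, $(\alpha_n)$ increases and $(\beta_n)$ decreases if $p<2$,
and the opposite holds if $p>2$. The two sequences thus converge in $L_1(Y)$ to
nonzero functions $\alpha$ and $\beta$. By \eqref{eq:atomic}, $\alpha=0$ on
$Y_{\rm at}$. By \eqref{eq:finite}, $\beta=0$ on $Y_{\rm fin}$. This proves (1)
and (2).

When both sequences are defined, $\alpha_0=\beta_0$. So $\beta\le\alpha$ if
$p<2$, and $\alpha\le\beta$ if $p>2$. The smaller function is nonzero and
vanishes on $Y_{\rm at}\cup Y_{\rm fin}$. This proves (3).

Let $A=R$. Then $\alpha_n=2^nH(a_{n,1}\otimes q_0)$ by unitary invariance, and
$\|a_{n,1}\otimes q_0\|_p^p=2^{-n}$. If $p<2$, then
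\[
 \|\alpha_n\wedge2^n\delta\chi\|\le\sup_{\|x\|_p=1}\|H(x)\wedge\delta\chi\| .
\]
Letting $n\to\infty$ and then $\delta\to0$, we get $\alpha=0$ on $Y_{\rm I}$.
This proves (4). It also proves (5), since $\beta\le\alpha$ then vanishes on
$Y_{\rm I}\cup Y_{\rm fin}$. If $p>2$, then $\|(\alpha_n-2^nc\chi)_+\|\ge c$ by
(G4). Dominated convergence gives $\int_{Y\setminus Y_{\rm I}}\alpha\ge c$. This
proves (4). It also proves (5), since $\alpha\le\beta$ vanishes on
$Y_{\rm fin}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
Proposition~\ref{prop:semifinite} gives the five relations which do not involve
$S_p$.

The spaces $\Cp^n$ do not embed into $L_p$ with uniformly bounded distortion.
Otherwise $\Cp$ would embed into an ultrapower of $L_p$, which is a commutative
$L_p$-space. By separability, it would embed into $L_p$, contrary to
Proposition~\ref{prop:semifinite}(2). In particular,
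$S_p\not\hookrightarrow L_p$.

Finally, suppose that $(T_1,T_2):L_p(S_p)\to\Cp\oplus L_p$ is an isomorphic
embedding. Let $e_{ij}$ be the matrix units of $\Cp^n\subset S_p$. By
Proposition~\ref{prop:semifinite}(1), the map
$f\mapsto(T_1(f\otimes e_{ij}))_{i,j\le n}$ is not bounded below on $L_p$. We can
therefore choose a unit vector $f\in L_p$ such that $T_1$ has arbitrarily small
norm on $f\otimes\Cp^n$. Then $x\mapsto T_2(f\otimes x)$ embeds $\Cp^n$ into
$L_p$ with distortion bounded independently of $n$, which is impossible.
\end{proof}

\end{document}
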